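\documentclass[10pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{MThm}{Main Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\arccosh}{arccosh}
\numberwithin{equation}{section}

\begin{document}
\title{Positive operators and the quantization of\\ Thurston's space of measured laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the length operators of quantum Teichm\"uller theory from simple closed curves to all measured laminations, on a punctured surface of any genus. This solves a problem of Chekhov and Penner, who treated the once-punctured torus in the sense of weak limits. Our operators are self-adjoint, depend continuously on the lamination, and satisfy the transcendental relation of the modular double. Their unitary groups quantize the earthquake flows. The construction follows the method of positive representations of split real quantum groups: we express the length as an integral of logarithms of positive operators, which add by the rule for $q^2$-commuting sums.
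\end{abstract}

\tableofcontents

\section{Introduction}

Thurston \cite{Th} completed the set of weighted simple closed curves on a surface $S$ to the space $\ML(S)$ of measured laminations, whose projectivization is the boundary of Teichm\"uller space. Hyperbolic length extends continuously to $\ML(S)$, and the Hamiltonian flows of the extended length functions are the earthquakes, see \cite{Ke}.

When $S$ has punctures, Teichm\"uller space was quantized by Chekhov and Fock \cite{CF} and by Kashaev \cite{Ka1}, see also \cite{FG}. The theory depends on
\begin{equation}
q=e^{\pi\bi b^2},\qquad \bi=\sqrt{-1},\quad b>0 .
\end{equation}
The trace of the holonomy along a non-peripheral simple closed curve $\gamma$ becomes an operator $G_\gamma\geq2$, and half of the length of $\gamma$ becomes
\begin{equation}\label{length}
L(\gamma)=\arccosh(G_\gamma/2).
\end{equation}
These operators were studied in \cite{Ka2,Te}.

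Chekhov and Penner \cite{CP} posed the problem of quantizing Thurston's boundary, that is, of finding the limit of $L(\gamma)/\|\gamma\|$ as $\gamma$ tends to a projective lamination. Here $\|\gamma\|$ is the intersection number with a fixed triangulation. They obtained weak limits on the once-punctured torus, along continued fraction approximations, and left other surfaces open. We know of no later solution, and of no proof, even on the torus, that the limits are essentially self-adjoint. The difficulty is that $G_\gamma$ is a Laurent polynomial of growing degree whose coefficients involve powers of $q$. The positivity behind the classical estimates is therefore lost.

Our starting point is the method of Frenkel and Ip \cite{FI}. They write each generator of a split real quantum group as an ordered sum of positive $q^2$-commuting monomials in cluster variables. Self-adjointness, and the transcendental relation
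\begin{equation}
(u+v)^{1/b^2}=u^{1/b^2}+v^{1/b^2},\qquad uv=q^2vu,
\end{equation}
then follow two terms at a time. We apply the same two-term rule to the \emph{corners} between arcs at a puncture. It attaches a positive operator to each corner, in such a way that a larger corner has a larger operator. These inequalities are uniform over all triangulations, and they replace the lost positivity.

We single out one puncture $m$ and give the other punctures arbitrary real perimeters. Let $\cH_s$ be the Chekhov--Fock space in which $m$ has perimeter $s$, and let $\cH=\int^\oplus_\R\cH_s\,ds$. These are spaces of square integrable functions on a vector space. We write $\cD_s\subset\cH_s$ and $\cD\subset\cH$ for the common domains of the position and momentum operators.

\begin{MThm}
Let $S$ have genus $g$ and $n\geq1$ punctures, with $2g-2+n>0$ and $(g,n)\ne(0,3)$. There is a unique family of nonnegative self-adjoint operators $L(\lambda)$ on $\cH$, $\lambda\in\ML(S)$, with common core $\cD$, such that
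\begin{itemize}
\item[(i)] on $\cD$ we have $L(\sum w_j\gamma_j)=\sum w_jL(\gamma_j)$ for every weighted multicurve,
\item[(ii)] the map $\lambda\mapsto L(\lambda)\psi$ is norm continuous for every $\psi\in\cD$.
\end{itemize}
Moreover,
\begin{itemize}
\item[(iii)] the quantum earthquakes $e^{\bi rL(\lambda)}$ are strongly continuous in $(r,\lambda)$ and equivariant under the pure mapping class group, and those of $\lambda$ and $\mu$ commute if $i(\lambda,\mu)=0$,
\item[(iv)] the operators $\widetilde L(\lambda)$ of the theory with parameter $b^{-1}$ satisfy $(e^{L(\lambda)})^{1/b^2}=e^{\widetilde L(\lambda)}$,
\item[(v)] the map $\lambda\mapsto L(\lambda)$ is injective and homogeneous,
\item[(vi)] for every $s\in\R$, the matrix elements on $\cD_s$ of the length operators of weighted multicurves extend continuously to $\ML(S)$.
\end{itemize}
\end{MThm}

Part (vi) gives the weak limits sought in \cite{CP}, for all surfaces, all perimeters and all approximating sequences. The stronger statements (i)--(v) are proved on $\cH$, where the perimeter of $m$ has Lebesgue spectrum. We do not prove them on one prescribed fibre $\cH_s$.

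The proof rests on an explicit formula. Cut the leaves of $\lambda$ along a transversal of measure $\delta$ issuing from $m$, and call the result $C_\delta\lambda$. Then
\begin{equation}\label{introformula}
L(\lambda)=L(C_\delta\lambda)+\int_0^\delta\Big(\log h(\lambda,p)+\frac s2\Big)dp ,
\end{equation}
where $h(\lambda,p)$ is the operator of a corner determined by the first returns of the leaf through $p$. These corners lie between two fixed ones, so continuity follows by dominated convergence. If $\lambda$ is minimal and not closed, then $L(C_\delta\lambda)$ is linear in suitable Darboux coordinates, and self-adjointness follows by letting $\delta\to0$.

Several ingredients come from earlier work. The cutting procedure is a form of Rauzy--Veech induction \cite{Ra,Ve}, and on the torus it reduces to the continued fraction recursion on which \cite{CP} is based. Sums of corners are the potentials of Goncharov and Shen \cite{GS}; on a punctured disc they give the Chevalley generators of the quantum group \cite{SS}. The self-adjointness argument is modelled on Nelson's commutator method \cite{RS}.

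In Section \ref{sec:lam} we describe the cutting of laminations. In Section \ref{sec:op} we construct the corner operators and relate them to the lengths of closed curves. Section \ref{sec:main} contains the proof of the Main Theorem, and Section \ref{sec:future} lists some further problems.

\section{Measured laminations}\label{sec:lam}

\subsection{Ends, corners and laminations}

Fix a complete hyperbolic metric of finite area on $S$ and a lift $\tilde m$ of $m$ to the ideal boundary of the universal cover. Arcs are simple geodesics between punctures, and a \emph{loop} is an arc from $m$ to $m$. Triangulations are ideal and may contain self-folded triangles. Two geodesic objects are called disjoint if they do not cross transversally.

An \emph{end} is a lift of an arc issuing from $\tilde m$. Ends are ordered from left to right, and a generator $\sigma$ of the stabilizer of $\tilde m$ shifts them to the right. A \emph{corner} is an interval $(t,t')$ between two ends whose arcs are disjoint. It is \emph{elementary} if $t$ and $t'$ are consecutive ends of some triangulation, and in that case $t'\leq\sigma t$. At $m$, and similarly at any other puncture,
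\begin{equation}\label{noturn}
\text{a simple geodesic cannot cross both $t$ and $\sigma t$,}
\end{equation}
since it would then cross its own translate by $\sigma$.

Let $\cM$ be the space of measured geodesic laminations whose support consists of a compact lamination and finitely many loops. The compactly supported ones form $\ML(S)$. Those consisting only of loops are called \emph{multiloops}. Let $\omega(\lambda)$ be the total weight of the loops in $\lambda$.

Given a triangulation, we use as coordinates the intersection numbers with the edges and the weights of the edges that are leaves. We picture $\lambda$ as a union of foliated bands, see \cite{Mo,PH}. Inside a triangle, a leaf either turns around a vertex or runs from a vertex to the opposite side. We use two standard facts.

\begin{itemize}
\item[(F1)] The leaves following a given finite itinerary form a band. Its width and its position on each edge are continuous piecewise linear functions of the coordinates. In particular $\omega$ is continuous, and the topology of $\cM$ does not depend on the triangulation.
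\item[(F2)] If $\lambda\in\cM$ is disjoint from a system $\cC$ of disjoint loops, then $\lambda$ is a limit of multiloops disjoint from $\cC$.
\end{itemize}

To see (F2), approximate the coordinates by rational ones, so that $\lambda$ consists of loops and closed curves $w_j\gamma_j$. Extend these loops and $\cC$ to a maximal system $\beta$ of disjoint loops. It crosses every $\gamma_j$. Twist $\beta$ about $kw_j/i(\beta,\gamma_j)$ times along each $\gamma_j$ and divide by $k$. The result tends to $\sum w_j\gamma_j$, and it is disjoint from $\cC$ and from the loops of $\lambda$.

Let $\alpha$ be a loop with ends $\alpha_1<\alpha_2<\sigma\alpha_1$. The side of $\alpha$ facing the corner $(\alpha_1,\alpha_2)$ determines a closed curve $\gamma$. If $\gamma$ is not peripheral, we say that $\alpha$ \emph{surrounds} $\gamma$. There are then two rays $\alpha_1^+<\alpha_2^-$ in this corner that spiral onto $\gamma$ without crossing it. If the arc of an end $t\in(\alpha_1,\alpha_2)$ is disjoint from $\alpha$, then it crosses $\gamma$, and $\alpha_1^+<t<\alpha_2^-$. For the Dehn twist $\tau$ along $\gamma$ of the appropriate sign, the sequence $\tau^jt$ is increasing, with limits $\alpha_1^+$ and $\alpha_2^-$ as $j\to-\infty$ and $j\to+\infty$.

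\subsection{Cutting along a transversal}

Fix an elementary corner $J_0=(t_0,t_1)$ of a triangulation. Let $e$ be a segment in its triangle that starts at $m$ and meets exactly the leaves of $\lambda$ turning around $J_0$. Using the transverse measure, we label these leaves by $p\in(0,w(\lambda))$, with $p$ increasing away from $m$.

For $0\leq\delta\leq w(\lambda)$, cut the leaves at all points $p<\delta$ and slide the free ends along $e$ to $m$. This gives $C_\delta\lambda\in\cM$. By \eqref{noturn}, straightening a new leaf near $m$ involves a bounded number of edges. Hence, by (F1), $C_\delta\lambda$ is continuous in $(\lambda,\delta)$. Cutting creates no new turns around vertices, and $C_{w(\lambda)}\lambda$ does not turn around $J_0$.

\begin{Def}
Go from $m$ along $e$ to $p$. Follow the leaf to the left until it reaches $m$ or returns to $e$ below $p$; in the second case continue along $e$ to $m$. Do the same to the right. If both paths are finite, they define two loops, and $J(\lambda,p)$ denotes the interval between their initial ends.
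\end{Def}

\begin{Lem}\label{cut}
Let $\mu$ be a finite union of disjoint loops, with parallel copies allowed, meeting $e$ at $p_1<\dots<p_r$. Let $\mu^j$ be obtained by cutting at $p_1,\dots,p_j$. Then $\mu^{j-1}$ is obtained from $\mu^j$ by replacing two loops $\beta_1,\beta_2$ by one loop $\beta_3$. These three loops bound a triangle that no loop of $\mu^j$ enters, and $J(\mu,p_j)$ is its corner between $\beta_1$ and $\beta_2$. Furthermore
\begin{equation}\label{nested}
J_0\subset J(\mu,p_r)\subset\dots\subset J(\mu,p_1).
\end{equation}
\end{Lem}
\begin{proof}
Slide the free ends along the two sides of $e$ in nested order. The pieces remain simple and disjoint. In the universal cover, a piece starting along $e$ leaves the triangle of $J_0$ through a side of $J_0$ and ends at an ideal point beyond that side. By \eqref{noturn} this point is not $\tilde m$. So the piece is essential, and $J_0\subset J(\mu,p_j)$.

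The two pieces $\beta_1,\beta_2$ cut at $p_j$ are the innermost ones along $e$. They are distinct because $\mu$ has no closed leaves. Rejoining them at $p_j$ gives $\beta_3$, and the thin region between the three loops is the required triangle. No loop of $\mu^{j-1}$ enters its corner $J(\mu,p_j)$. Since $J(\mu,p_{j-1})$ is bounded by two such loops and contains $J_0$, it contains $J(\mu,p_j)$.
\end{proof}

\subsection{Stability of the corners}

Suppose $p$ is the lowest point on $e$ of a closed leaf $\gamma$. Going along $e$ to $p$, once around $\gamma$ and back defines a loop $\alpha$ surrounding $\gamma$, with $J_0\subset(\alpha_1,\alpha_2)$. We call such a point $p$ \emph{periodic}.

\begin{Lem}\label{stable}
Let multiloops $\mu_k$ converge to $\lambda\in\cM$. For almost every $p\in(0,w(\lambda))$ one of the following holds.
\begin{itemize}
\item[(a)] The corner $J(\lambda,p)$ is defined, and $J(\mu_k,p)=J(\lambda,p)$ for large $k$.
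\item[(b)] The point $p$ is periodic, with loop $\alpha$. For large $k$ the corner $J(\mu_k,p)$ is $(\alpha_1,u_k)$ or $(u_k,\alpha_2)$. We have $u_k\to\alpha_2^-$ along the indices of the first kind, and $u_k\to\alpha_1^+$ along those of the second kind.
\end{itemize}
\end{Lem}
\begin{proof}
By Poincar\'e recurrence, almost every leaf through $e$ is a loop or returns to $e$ infinitely often in both directions. The first return map on pairs (point, direction) preserves the measure.

On the leaves of the second kind that are not closed, let $f$ be the infimum of the positions on the forward orbit, including the initial point. The function $f$ does not decrease along orbits, so it is invariant almost everywhere. Thus almost every point of the set $\{f=p\}$ never returns to this set, and the set is null. It follows that $J(\lambda,p)$ is defined for almost every non-periodic $p$.

Discard the countably many points on singular leaves. The corner $J(\lambda,p)$ is then determined by two finite itineraries and finitely many strict inequalities between positions. So (a) follows from (F1).

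Now let $p$ be periodic and interior to its band. By (F1), the leaves of $\mu_k$ near $p$ follow $\gamma$ once and return to $e$ shifted by some $\epsilon_k\to0$. We have $\epsilon_k\neq0$ because $\mu_k$ has no closed leaves. In one direction the leaf through $p$ therefore returns below $p$ after one period, and this gives the loop $\alpha$. In the other direction it drifts upwards, and the number of periods for which it follows $\gamma$ tends to infinity. This gives (b).
\end{proof}

In particular, for almost every non-periodic $p$ the corner $J(\lambda,p)$ is elementary and contains $J_0$, and these corners increase as $p$ decreases.

\section{Positive operators}\label{sec:op}

\subsection{Sums of $q^2$-commuting monomials}

Consider an irreducible Weyl system attached to a finite-dimensional real vector space with a skew form. We identify a vector with its self-adjoint \emph{linear} operator, so that
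\begin{equation}
[\xi,\eta]=-2\pi\bi b^2\langle\xi,\eta\rangle .
\end{equation}
The operators $e^\xi$ are called \emph{monomials}. For a positive operator $A$ we put $A[\psi]=\|A^{1/2}\psi\|^2$. Inequalities between positive operators are inequalities of closed forms, and $\dotplus$ is the form sum. Let $N\geq1$ be the harmonic oscillator. The common domain of the linear operators is $\cD=\Dom\sqrt N$, with norm $\|\psi\|_1=\|\sqrt N\psi\|$.

Let $\Phi_b=\Phi_{1/b}$ be Faddeev's quantum dilogarithm \cite{Fa}. It has modulus one on $\R$ and has no zeros or poles for $|\mathrm{Im}\,X|<(b+b^{-1})/2$. For real $X$ and $0\leq y\leq b/2$ it satisfies
\begin{equation}\label{Phi}
|\Phi_b(X-\bi y)|\asymp1+e^{2\pi Xy},\qquad |\Phi_b(X-\bi b/2)|^2=1+e^{2\pi bX}.
\end{equation}
For a linear operator $x$ put $U=\Phi_b(x/2\pi b)^*$. Then
\begin{equation}\label{phi}
U\xi U^*=\xi+\langle\xi,x\rangle\,\phi(x),
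\end{equation}
where $\phi(x)-\max(x,0)$ is a bounded function. In particular $U$ preserves $\cD$.

The next lemma is the version for forms of the two-term rule of \cite{BT} used in \cite{FI}.

\begin{Lem}\label{two}
If $\langle\xi,x\rangle=1$, then $e^\xi\dotplus e^{\xi+x}=Ue^\xi U^*$. If $\langle\xi,x\rangle=-1$, then $e^\xi\dotplus e^{\xi+x}=U^*e^\xi U$.
\end{Lem}
\begin{proof}
In the first case take $x=2\pi bX$ and $\xi=-\bi b\,d/dX$ on $L^2(\R)$. The domain of $e^{\xi/2}$ consists of the functions holomorphic in $-b/2<\mathrm{Im}\,X<0$ with bounded $L^2$ norms on horizontal lines, and $e^{\xi/2}\psi(X)=\psi(X-\bi b/2)$. We have $\xi+x=e^{-\pi\bi X^2}\xi e^{\pi\bi X^2}$ and $|e^{\pi\bi(X-\bi y)^2}|=e^{2\pi Xy}$. So by \eqref{Phi}, $\Phi_b\psi\in\Dom e^{\xi/2}$ if and only if $\psi\in\Dom e^{\xi/2}\cap\Dom e^{(\xi+x)/2}$. In that case
\[
e^\xi[\Phi_b\psi]=\int(1+e^{2\pi bX})|\psi(X-\bi b/2)|^2dX=e^\xi[\psi]+e^{\xi+x}[\psi].
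\]
The second case follows by complex conjugation.
\end{proof}

\begin{Lem}\label{logs}
\begin{itemize}
\item[(a)] There is an absolute constant $C_0$ with the following property. If $M\geq2$, $h\leq M$ and $h^{-1}\leq M$, then $\|(\log h)\psi\|\leq C_0\|(\log M)\psi\|$.
\item[(b)] Every finite form sum of monomials is at most $M=Ce^{c\sqrt N}$ for some constants $C,c$.
\item[(c)] Let $M$ be as in (b). If $h_k^{\pm1}\leq M$ and $h_k\to h$ in the strong resolvent sense, with $h$ injective, then $(\log h_k)\psi\to(\log h)\psi$ for all $\psi\in\cD$.
\end{itemize}
\end{Lem}
\begin{proof}
(a) The function $f(y)=\int_1^\infty\frac{y}{y+r}\frac{\log r}{r}\,dr$ is positive and operator monotone. For $y\geq1$ it satisfies
\[
\tfrac14\log^2y\leq f(y)\leq\tfrac12\log^2y+\log y+1 .
\]
Hence $\log^2h\leq4f(h)+4f(h^{-1})\leq8f(M)\leq C_0^2\log^2M$.

(b) Writing $\xi$ in creation and annihilation operators gives $\|\xi^k\psi\|\leq C^k(\|N^{k/2}\psi\|+k^{k/2}\|\psi\|)$. Now sum the series for $e^{\xi/2}$.

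(c) For $\psi\in\Dom M^{1/2}$ the numbers $h_k[\psi]+h_k^{-1}[\psi]$ are bounded. So the tails of $\log h_k$ are uniformly small on $\psi$, and the claim follows from the convergence of bounded continuous functions of $h_k$. Such vectors are dense in $\cD$, and (a) gives a uniform bound.
\end{proof}

We say that self-adjoint operators $Z,Z'$ are \emph{$c$-commuting} if $\|[e^{\bi rZ},e^{\bi r'Z'}]\|\leq c|rr'|$ for all real $r,r'$. In that case $e^{\bi rZ}$ preserves $\Dom Z'$, and
\begin{equation}\label{ccomm}
\|[Z',e^{\bi rZ}]\|\leq c|r| .
\end{equation}
We call $Z$ \emph{tame} if $\cD\subset\Dom Z$ and $Z$ is $c$-commuting with each linear operator, for some $c$ depending on that operator. Linear operators are tame.

\begin{Lem}\label{tame}
Let $\Sigma=e^{\xi_1}\dotplus\dots\dotplus e^{\xi_k}$, let $\eta$ be linear, and put $c=2\pi b^2\max_j|\langle\eta,\xi_j\rangle|$. Then
\begin{equation}\label{scale}
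e^{-c|r|}\Sigma\leq e^{\bi r\eta}\Sigma e^{-\bi r\eta}\leq e^{c|r|}\Sigma .
\end{equation}
If $\Sigma\geq2$, then $\eta$ and $\log\Sigma$ are $c$-commuting, and $\log\Sigma$ is tame.
\end{Lem}
\begin{proof}
Conjugation multiplies $e^{\xi_j}$ by $e^{2\pi b^2r\langle\eta,\xi_j\rangle}$, which gives \eqref{scale}. Since $\log$ is operator monotone, conjugation changes $\log\Sigma$ by an operator of norm at most $c|r|$. Now use Duhamel's formula and Lemma \ref{logs}.
\end{proof}

\subsection{Quantization of the corners}

Let $T$ be a triangulation. The Chekhov--Fock theory is built on the span of the shear coordinates $x_k$ of its edges, with the Weil--Petersson form. We adjoin a vector $\xi_J$ for each elementary corner $J$ of $T$, subject to
\begin{equation}
\xi_{J'}-\xi_J=x_k\quad\text{if $J'$ follows $J$ across an end of $k$.}
\end{equation}
This adds one dimension. If $l,r$ are the sides of $J$ and $o$ is the third side of its triangle, we set
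\begin{equation}\label{form}
\langle\xi_J,x_k\rangle=\delta_{kl}+\delta_{kr}-\delta_{ko}.
\end{equation}
Differences of these numbers give the Weil--Petersson form, so the definition is consistent; it also fixes our sign convention.

The perimeter of $m$ is $s=\xi_{\sigma J}-\xi_J$. It commutes with all $x_k$, while $\langle\xi_J,s\rangle=2$. The radical of the form is spanned by the other perimeters, to which we give fixed real values. The resulting irreducible Weyl system acts on the space $\cH=\int^\oplus\cH_s\,ds$ of the introduction.

Let $T'$ be obtained by flipping an edge $k$, and put $U=\Phi_b(x_k/2\pi b)^*$. The shear coordinates of $T'$ are given by the formulas of \cite{CF}. The corners change as follows.
\begin{itemize}
\item If $J$ and the next corner are separated by an end of $k$, they merge into a corner with exponent $U\xi_JU^*$.
\item If $J$ is opposite to $k$, it splits into a left and a right corner, with exponents $U(\xi_J+x_k)U^*$ and $U\xi_JU^*$.
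\item All other corners keep their exponents.
\end{itemize}
These are the usual quantum mutations, with $\xi_J$ in the role of a frozen variable.

We use the following published results. The triangulations containing a given system of arcs are connected by flips that preserve it, and all relations between flips follow from the square and pentagon relations \cite{Har,Hat}. Quantum mutations satisfy these relations \cite{CF,Ka1,FG}. Hence every triangulation has a well defined Weyl system on $\cH$. By \eqref{phi} they all have the same domain $\cD$.

\begin{Prop}\label{corners}
For a corner $J=(t,t')$, choose a triangulation containing the arcs of $t$ and $t'$. Let $h(J)$ be the form sum of the monomials $e^{\xi_{J'}}$ over its elementary corners $J'\subset J$. Then $h(J)$ does not depend on the triangulation, and
\begin{equation}\label{mono}
J_1\subset J_2\quad\Longrightarrow\quad h(J_1)\leq h(J_2).
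\end{equation}
\end{Prop}
\begin{proof}
By \eqref{form} and Lemma \ref{two}, whenever a flip merges or splits corners, the monomial of the large corner is the form sum of the monomials of the two small ones. This proves independence. It also shows that $Q=\bigcap_J\Dom e^{\xi_J/2}$ is the same for all triangulations.

Fix $\psi\in Q$. On the ends of one triangulation, $h(t,t')[\psi]=F(t')-F(t)$ for a function $F$ that is unique up to a constant. These functions agree on common ends under a flip. Each square or pentagon relation leaves some end fixed. So they glue to one function $F$ on all ends.

We claim that $F$ is increasing. Let $t<t'$, and start from a triangulation containing the arc of $t$. Repeatedly flipping the first edge crossed by $t'$ leads to a triangulation containing the arc of $t'$ \cite{Mo}. At each step the elementary corner containing $t'$ is split, so its left side stays fixed or moves to the right across a corner. Hence $F(t)\leq F(t')$, and \eqref{mono} holds on $Q$.

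Finally $Q$ is a form core for $h(J_2)$. Indeed, the Weyl group acts strongly continuously on its form domain, with exponential growth. Averaging a vector over this group against narrow Gaussians gives vectors of $Q$ that converge to it in the form norm.
\end{proof}

Let $t,t'$ be lifts to $\tilde m$ of the two ends of a loop $\alpha$. Choose a triangle with side $\alpha$, let $J,J'$ be its corners adjacent to $t,t'$, and put
\begin{equation}
a(t,t')=-\tfrac12(\xi_J+\xi_{J'}).
\end{equation}
This is the logarithm of the quantum $\lambda$-length of $\alpha$. Passing to the triangle on the other side adds $x_\alpha$ to one exponent and subtracts it from the other. A flip of another side of the triangle adds $\phi(\pm x_k)$ to one exponent and subtracts it from the other. So $a(t,t')$ depends on no choices. We have
\begin{equation}\label{aprops}
a(\sigma t,t')=a(t,t')-s/2,\qquad \langle a(t,t'),x_k\rangle=-\delta_{k\alpha}.
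\end{equation}

Fix an end $t_0$. We put $a_\alpha=a(t,t')$, with $t,t'$ chosen in the window $(t_0,\sigma t_0]$, and we define on $\cD$
\begin{equation}
L\Big(\sum w_j\alpha_j\Big)=\sum w_ja_{\alpha_j}
\end{equation}
for every multiloop. This is a linear operator in any triangulation containing the multiloop. Changing the window adds $s/2$ times the signed weight of the ends between the two windows. By (F1) this weight is a continuous function on $\cM$, and it vanishes on $\ML(S)$. We may therefore choose the window as convenient.

\begin{Prop}\label{triangle}
Let the loops $\beta_1,\beta_2,\beta_3$ bound a triangle whose corner $J$ between $\beta_1$ and $\beta_2$ contains $J_0=(t_0,t_1)$. With the window $(t_0,\sigma t_0]$, we have on $\cD$
\begin{equation}
a_{\beta_3}=a_{\beta_1}+a_{\beta_2}+\log h(J)+s/2 .
\end{equation}
\end{Prop}
\begin{proof}
Let $J',J''$ be the lifts of the other two corners that lie between $J$ and $\sigma J$. Their sides lie in the window. So does the right side of $J$, while its left side must be shifted by $\sigma$. By \eqref{aprops},
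\[
a_{\beta_3}=-\tfrac12(\xi_{J'}+\xi_{J''}),\qquad a_{\beta_1}+a_{\beta_2}=-\tfrac12(2\xi_J+\xi_{J'}+\xi_{J''})-\tfrac s2 .\qedhere
\]
\end{proof}

We also record a uniform bound. The exponents of two corners of one triangulation differ by the sum of the $x_k$ between them. So \eqref{form} gives the following.
\begin{equation}\label{bounded}
\parbox{0.8\textwidth}{For corners of one triangulation lying within a bounded number of periods of each other, $\langle\xi_J,\xi_{J'}\rangle$ is bounded independently of the triangulation.}
\end{equation}

\subsection{Closed curves}

Let $\alpha$ surround $\gamma$, and put $\Lambda=e^{a(\alpha_1,\alpha_2)}$. In a triangulation containing $\alpha$, the exponents of the corners inside $(\alpha_1,\alpha_2)$ differ by shear coordinates other than $x_\alpha$. By \eqref{aprops} they all have the same bracket with $a(\alpha_1,\alpha_2)$. The first and the last of them add up to $-2a(\alpha_1,\alpha_2)$, so this bracket is zero. Thus $\Lambda$ commutes with the operators of these corners, and we may define
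\begin{equation}\label{G}
G_\alpha=\Lambda\, h(\alpha_1,\alpha_2),\qquad P_\alpha=\arccosh(G_\alpha/2).
\end{equation}
Let $x_1,\dots,x_k$ be the shear coordinates at the ends between $\alpha_1$ and $\alpha_2$. Then $G_\alpha\geq2$ is the form sum of the monomials with exponents
\[
x_1+\dots+x_j-\tfrac12(x_1+\dots+x_k),\qquad 0\leq j\leq k .
\]
This is the Weyl ordered trace of the holonomy along $\gamma$, that is, the operator $G_\gamma$ of \eqref{length}. Its independence of $\alpha$ will also follow from Theorem \ref{extension}.

\begin{Prop}\label{spiral}
Let $J$ be an elementary corner of the form $(\alpha_1,u)$ or $(u,\alpha_2)$. Then $h(J)\leq\Lambda^{-1}e^{P_\alpha}$. If $u\to\alpha_2^-$ in the first case, or $u\to\alpha_1^+$ in the second, then $h(J)\to\Lambda^{-1}e^{P_\alpha}$ in the strong resolvent sense.
\end{Prop}
\begin{proof}
The two cases are symmetric, and we treat the first. Take a triangle with side $\alpha$ and corners $(\alpha_1,u)$ and $(v,\alpha_2)$. Since $\gamma$ is not peripheral, $u<v$. Put
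\[
A_j=\Lambda\,h(\alpha_1,\tau^ju),\qquad Y_j=\Lambda\,h(\tau^ju,\tau^jv),\qquad G=G_\alpha .
\]
Then $G=A_j\dotplus Y_j\dotplus A_j^{-1}$. Choose $r$ with $\tau^ru>v$. By \eqref{mono},
\begin{equation}\label{AY}
A_j\leq A_{j+1},\qquad A_j\dotplus Y_j\leq A_{j+r}\leq G .
\end{equation}
Hence $Y_j[\psi]\to0$ as $j\to\pm\infty$, for every $\psi\in\Dom G^{1/2}$. Also $A_j^{\pm1}\leq G$. By monotone convergence of forms, $X_j=\log A_j$ has strong resolvent limits $X_{\pm\infty}$.

Let $E(y)=e^{-y^2}$. Moving the square root of a monomial of $Y_j$ past $E(X_j)$ shifts the argument of $E$ by an imaginary constant independent of $j$. Therefore $Y_j[E(X_j)\psi']\leq CY_j[\psi']$. For $\psi\in\Dom G$ and $\psi'\in\Dom G^{1/2}$, the Cauchy--Schwarz inequality now gives
\[
\big|\langle G\psi,E(X_j)\psi'\rangle-\langle\psi,2\cosh(X_j)E(X_j)\psi'\rangle\big|\leq C\,Y_j[\psi]^{1/2}\,Y_j[\psi']^{1/2}\longrightarrow0 .
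\]
So $G$ agrees with $2\cosh X_{\pm\infty}$ on $E(X_{\pm\infty})\Dom G^{1/2}$. This space is a core for $2\cosh X_{\pm\infty}$. Both operators are self-adjoint, so they are equal, and $|X_{\pm\infty}|=P_\alpha$.

It remains to find the sign. Let $\psi$ lie in a spectral subspace $\{-R\leq X_{+\infty}\leq0\}$. Then $\psi\in\Dom G$, and by \eqref{AY}
\[
A_0[\psi]+Y_0[\psi]\leq e^{X_{+\infty}}[\psi]=e^{-P_\alpha}[\psi]\leq e^{X_{-\infty}}[\psi]\leq A_0[\psi].
\]
Since $Y_0$ is injective, $\psi=0$. Thus $X_{+\infty}=P_\alpha$, which means that $A_j$ increases to $e^{P_\alpha}$.

Taking $j=0$ gives the inequality. If $u_k\to\alpha_2^-$, then for each $j$ and all large $k$ we have
\[
\Lambda^{-1}A_j\leq h(\alpha_1,u_k)\leq\Lambda^{-1}e^{P_\alpha}.
\]
The resolvents at $-1$ are squeezed in the opposite order, so they converge strongly.
\end{proof}

\section{Main theorem}\label{sec:main}

\subsection{The integral formula}

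Fix an elementary corner $J_0=(t_0,t_1)$ and the window $(t_0,\sigma t_0]$. For $\lambda\in\cM$ and almost every $p$, we define
\begin{equation}
h(\lambda,p)=\begin{cases}h(J(\lambda,p))&\text{if $p$ is not periodic,}\\ \Lambda^{-1}e^{P_\alpha}&\text{if $p$ is periodic with loop $\alpha$.}\end{cases}
\end{equation}
An elementary corner containing $J_0$ lies in $W_0=(\sigma^{-1}t_1,\sigma t_0)$. So Propositions \ref{corners} and \ref{spiral} give
\begin{equation}\label{sandwich}
h(J_0)\leq h(\lambda,p)\leq h(W_0).
\end{equation}
By Lemma \ref{logs},
\begin{equation}\label{uniform}
\|\log h(\lambda,p)\,\psi\|\leq C\|\psi\|_1,
\end{equation}
where $C$ does not depend on $\lambda$ or $p$.

\begin{Thm}\label{extension}
The map $L$ extends uniquely from multiloops to $\cM$ so that $\lambda\mapsto L(\lambda)\psi$ is continuous for every $\psi\in\cD$. For every elementary corner $J_0$ and every $\delta\leq w(\lambda)$, the extension satisfies
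\begin{equation}\label{formula}
L(\lambda)=L(C_\delta\lambda)+\int_0^\delta\Big(\log h(\lambda,p)+\frac s2\Big)dp\qquad\text{on }\cD .
\end{equation}
It is linear in the transverse measure on a fixed support, and $L(\gamma)=P_\alpha$ whenever $\alpha$ surrounds $\gamma$.
\end{Thm}
\begin{proof}
For a single loop, \eqref{formula} is obtained by applying Lemma \ref{cut} and Proposition \ref{triangle} at each cut point. The corner $J(\mu,p)$ depends only on the leaf through $p$. Integrating over the leaves therefore gives \eqref{formula} for every multiloop.

Let multiloops $\mu_k$ converge to $\lambda$. By Lemma \ref{stable}, Proposition \ref{spiral} and Lemma \ref{logs}(c),
\[
\log h(\mu_k,p)\,\psi\longrightarrow\log h(\lambda,p)\,\psi
\]
for almost every $p$. By \eqref{uniform} the integrals converge as well.

Choose a triangulation $T_0$ in which every puncture other than $m$ lies inside a self-folded triangle. By \eqref{noturn}, leaves turn only around corners at $m$. Cut completely at each of these corners in turn. The resulting multiloops $\mu_k'$ converge, and their leaves cross at most one edge. They are thus supported on a fixed finite set of loops, so $L(\mu'_k)\psi$ converges. The difference $L(\mu_k)\psi-L(\mu_k')\psi$ is a finite sum of convergent integrals and of terms due to changes of window.

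Hence $L(\mu_k)\psi$ converges for every sequence of multiloops tending to $\lambda$. Multiloops are dense by (F2), so the limit defines a continuous extension, and \eqref{formula} passes to the limit. The iterated formula is an integral over the leaves of a function of the leaf, which gives linearity.

Finally let $\alpha$ surround $\gamma$. In a triangulation containing $\alpha$, take for $J_0$ a corner inside $(\alpha_1,\alpha_2)$ other than the first and the last. The points $p<1$ are periodic with loop $\alpha$, and $C_1\gamma=\alpha$. Since $a_\alpha=a(\alpha_1,\alpha_2)-s/2$, formula \eqref{formula} gives
\[
L(\gamma)=a_\alpha+\big(P_\alpha-a(\alpha_1,\alpha_2)\big)+s/2=P_\alpha .\qedhere
\]
\end{proof}

Weighted multicurves are dense in $\ML(S)$. So the operators $L(\lambda)$, $\lambda\in\ML(S)$, are symmetric and nonnegative on $\cD$, and they are uniquely determined by (i) and (ii).

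\subsection{Self-adjointness}

Recall that convergence on a common core of self-adjoint operators implies strong resolvent convergence, and hence strong convergence of the unitary groups \cite[Section VIII.7]{RS}.

\begin{Lem}\label{commute}
Let $\lambda'\in\ML(S)$ be disjoint from a system $\cC$ of disjoint loops, and suppose that $L(\lambda')$ is essentially self-adjoint on $\cD$. Then its closure commutes strongly with $s$, with $a_\alpha$ and $G_\alpha$ for $\alpha\in\cC$, and with $h(J)$ for every corner $J$ bounded by ends of $\cC$.
\end{Lem}
\begin{proof}
By (F2) there are multiloops $\mu_k\to\lambda'$ disjoint from $\cC$, and $\omega(\mu_k)\to0$. Let $\Sigma$ be one of $e^s$, $e^{a_\alpha}$, $G_\alpha$, $h(J)$. In a triangulation containing $\mu_k$ and $\cC$, the operator $\Sigma$ is a form sum of monomials and $L(\mu_k)$ is linear. By \eqref{bounded}, inequality \eqref{scale} holds for $\eta=L(\mu_k)$ with $c=O(\omega(\mu_k))$. Hence $[e^{\bi rL(\mu_k)},(1+\Sigma)^{-1}]\to0$ in norm. Now let $k\to\infty$.
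\end{proof}

\begin{Lem}\label{core}
Let $A$ be self-adjoint with core $\cD$. Let $Z,Z_0$ be tame and $c$-commuting, and suppose both commute strongly with $A$. For every $\psi\in\cD$ and either sign, there are $\chi_k\in\cD$ with
\begin{equation}
(Z+A\mp\bi)\chi_k\to\psi,\qquad \limsup\|Z_0\chi_k\|\leq\|Z_0\psi\|+c\|\psi\| .
\end{equation}
\end{Lem}
\begin{proof}
Give $\mathcal E=\Dom A\cap\Dom Z\cap\Dom Z_0$ the joint graph norm. The vector
\[
\chi=\pm\bi\int_0^\infty e^{-r}e^{\mp\bi rZ}e^{\mp\bi rA}\psi\,dr
\]
lies in $\mathcal E$ and satisfies $(Z+A\mp\bi)\chi=\psi$. By \eqref{ccomm}, $\|Z_0\chi\|\leq\|Z_0\psi\|+c\|\psi\|$. It therefore suffices to show that $\cD$ is dense in $\mathcal E$.

Put $R_\epsilon=e^{-\epsilon^2Z_0^2}e^{-\epsilon^2Z^2}$, and write each factor as an average of the corresponding unitary group. Then \eqref{ccomm} shows that $R_\epsilon$ preserves $\cD$ and maps $\cH$ boundedly into $\Dom Z\cap\Dom Z_0$. It also shows that $R_\epsilon\to1$ strongly on $\mathcal E$. Moreover $R_\epsilon$ commutes with $A$. Given $\chi\in\mathcal E$, choose $\chi_k\in\cD$ converging to it in the graph norm of $A$. Then $R_\epsilon\chi_k\to R_\epsilon\chi$ in $\mathcal E$, and we let $\epsilon\to0$.
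\end{proof}

\begin{Thm}\label{esa}
For every $\lambda\in\ML(S)$, the operator $L(\lambda)$ is essentially self-adjoint on $\cD$.
\end{Thm}
\begin{proof}
We use induction on the number of minimal components, the case $\lambda=0$ being trivial. Choose a corner $J_0$ of $T_0$ around which $\lambda$ turns. Let $\lambda_1$ be the component that the transversal $e$ meets first, and write $\lambda=\lambda_1+\lambda'$. An initial segment $I$ of $e$ has positive $\lambda_1$-measure and misses $\lambda'$. By induction, the closure $A$ of $L(\lambda')$ is self-adjoint.

Suppose first that $\lambda_1=w\gamma$ is closed. The loop $\alpha$ at its lowest point is disjoint from $\lambda'$. The operator $Z=w\log G_\alpha$ is tame by Lemma \ref{tame}, and it commutes with $A$ by Lemma \ref{commute}. By Lemma \ref{core} with $Z_0=Z$, the sum $Z+A$ is essentially self-adjoint on $\cD$. Since $0\leq\log G_\alpha-P_\alpha\leq\log2$, so is $L(\lambda)$.

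Suppose now that $\lambda_1$ is not closed. Take a generic $\delta>0$ smaller than the $\lambda_1$-measure of $I$. Every half-leaf of $\lambda_1$ is dense, so $C_\delta\lambda_1$ is a multiloop of total weight $\delta$. By Lemmas \ref{cut} and \ref{stable}, $J_\delta=J(\lambda_1,\delta)=(u,v)$ is a corner of a triangle whose sides are disjoint from $C_\delta\lambda_1$. Let $\cC$ consist of these sides and the loops of $C_\delta\lambda_1$. All of them are made of pieces of $I$ and of leaves of $\lambda_1$, so they are disjoint from $\lambda'$. Put
\[
W=(\sigma^{-1}v,\sigma u),\qquad \Sigma=h(W)\dotplus h(J_\delta)^{-1},\qquad Z_0=\log\Sigma,\qquad Z=L(C_\delta\lambda_1)+\frac{\delta s}2 .
\]
In a triangulation containing $\cC$, the operator $Z$ is linear and $\Sigma\geq2$ is a form sum of monomials. By Lemma \ref{tame} and \eqref{bounded}, $Z$ and $Z_0$ are tame and $c$-commuting with $c=O(\delta)$. By Lemma \ref{commute}, both commute with $A$.

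For almost every $p<\delta$ the corner $J(\lambda_1,p)$ is elementary and contains $J_\delta$, so it lies in $W$. Hence $h(\lambda_1,p)^{\pm1}\leq\Sigma$. By \eqref{formula} and Lemma \ref{logs}(a),
\begin{equation}\label{error}
\|(L(\lambda_1)-Z)\chi\|\leq C_0\,\delta\,\|Z_0\chi\|,\qquad\chi\in\cD .
\end{equation}
On the other hand $J_0\subset J_\delta$ and $W\subset W_0$, so $\Sigma\leq h(W_0)\dotplus h(J_0)^{-1}$. Therefore $\|Z_0\psi\|\leq C\|\psi\|_1$, with $C$ independent of $\delta$.

Let $\psi\in\cD$ and take $\chi_k$ from Lemma \ref{core}. By \eqref{error},
\[
\limsup_k\|(L(\lambda)\mp\bi)\chi_k-\psi\|\leq C_0\,\delta\,\big(C\|\psi\|_1+c\|\psi\|\big).
\]
The right side tends to zero with $\delta$. So $(L(\lambda)\mp\bi)\cD$ is dense for both signs.
\end{proof}

From now on $L(\lambda)$ denotes the closure. Parts (i) and (ii) of the Main Theorem are proved, and so is the continuity in (iii).

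\subsection{Earthquakes, duality and the classical limit}

Let $\pi$ be the projective representation of the pure mapping class group. We have $\pi(f)G_\gamma\pi(f)^{-1}=G_{f\gamma}$. Passing to strong resolvent limits gives $\pi(f)L(\lambda)\pi(f)^{-1}=L(f\lambda)$.

\begin{Prop}
If $i(\lambda,\mu)=0$, then $L(\lambda)$ and $L(\mu)$ commute strongly.
\end{Prop}
\begin{proof}
Suppose the operators of the minimal components of a lamination commute. By Theorem \ref{esa}, its unitary group is then the product of their groups. So it suffices to treat two minimal laminations, which are disjoint or have the same support.

Of two disjoint closed curves, the one met first by a transversal is surrounded by a loop disjoint from the other. They therefore commute by Lemma \ref{commute}. Two minimal laminations with disjoint supports are limits of disjoint multicurves, so they commute as well.

If the supports coincide and are not closed, cut both laminations along the same short segment of $e$. We obtain two multiloops on the same system of loops, with small total weights. By \eqref{bounded} their unitary groups commute up to a phase close to $1$. Now shrink the segment and use \eqref{formula}.
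\end{proof}

This completes (iii). For (iv), note that the commutation relations and the flips of the operators $\xi_J/b$ and $x_k/b$ are unchanged when $b$ is replaced by $b^{-1}$, because $\Phi_b=\Phi_{1/b}$. Hence $\widetilde L=b^{-2}L$ on multiloops, and by continuity on $\ML(S)$. This is the transcendental relation.

Homogeneity is part of Theorem \ref{extension}. A lamination in $\ML(S)$ is determined by its intersection numbers, so the rest of (v) follows from the next proposition.

For $\nu\in\ML(S)$, let $w_J(\nu)$ be the measure of the leaves turning around an elementary corner $J$. Assign to $\xi_J$ the value $-2w_J(\nu)$, and to $x_k$ the corresponding tropical shear coordinate of $\nu$. This defines a value $\eta(\nu)$ for every linear operator $\eta$ of a given triangulation. Fix a unit vector $\psi\in\cD$, and let $\psi_R$ be its Weyl translate that shifts every linear operator $\eta$ of $T_0$ by $R\,\eta(\nu)$.

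\begin{Prop}
For all $\lambda,\nu\in\ML(S)$ we have $R^{-1}\langle\psi_R,L(\lambda)\psi_R\rangle\to i(\lambda,\nu)$ as $R\to+\infty$.
\end{Prop}
\begin{proof}
The values $\eta(\nu)$ change under a flip by the formulas \eqref{phi} with $\phi(x)$ replaced by $\max(x,0)$. This function is Lipschitz and differs from $\phi$ by a bounded amount. By induction on the number of flips,
\[
\|(\eta-R\,\eta(\nu))\psi_R\|=O(1)
\]
for every linear operator $\eta$ of any fixed triangulation. In particular $a_\alpha$ has expectation $R\,i(\alpha,\nu)+O(1)$, and $s$ has bounded expectation.

By additivity we may assume that $\lambda$ is minimal. If it is not closed, then \eqref{formula} and \eqref{uniform} show that the expectation of $L(\lambda)$ is $R\,i(C_\delta\lambda,\nu)+O(\delta R)+O_\delta(1)$. Now let $R\to\infty$ and then $\delta\to0$.

If $\lambda=\gamma$ is closed, the largest value at $\nu$ of an exponent of $G_\alpha$ is the tropical trace $i(\gamma,\nu)$. The corresponding monomial bounds $G_\alpha$ from below. Undoing the translation in a triangulation containing $\alpha$ turns $\psi_R$ into a bounded family in $\cD$, and turns $G_\alpha$ into an operator that is at most $e^{R\,i(\gamma,\nu)}G_\alpha$. So $\log G_\alpha$ has expectation $R\,i(\gamma,\nu)+O(1)$.
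\end{proof}

\begin{Cor}
If simple closed curves $\gamma_k$ converge projectively to $\lambda\ne0$, then $L(\gamma_k)/\|\gamma_k\|$ converges to $L(\lambda)/\|\lambda\|$, both strongly on $\cD$ and in the strong resolvent sense. Distinct points of Thurston's boundary give non-proportional limits.
\end{Cor}

\subsection{Fixed perimeter}

It remains to prove (vi). We repeat the proof of Theorem \ref{extension} with expectation values in place of vectors.

Choose a complement to the perimeters in the span of the shear coordinates of $T_0$, and let $\cH'$ be its Weyl representation. Choose a linear operator $\theta$ that commutes with this complement and differs from the $\xi_J$ by combinations of shear coordinates. Then $\cH=L^2(\R;\cH')$, where $s$ is the coordinate on $\R$ and $\theta$ generates its translations. This identifies all the spaces $\cH_s$ with $\cH'$, and all the $\cD_s$ with one space $\cD'$.

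\begin{Prop}
For every $s\in\R$ and $\psi\in\cD'$, the expectation in $\psi$ of the length operator of a weighted multicurve on $\cH_s$ extends continuously to $\ML(S)$.
\end{Prop}
\begin{proof}
By \eqref{phi}, for an elementary corner $J$ of any triangulation, $\xi_J-\theta$ is a finite combination of operators $x_k$ and $\phi(x_k)$ from various triangulations. It therefore acts on each fibre, and its expectation $f_J(s)$ in $\psi$ is continuous in $s$. The same holds for $L^\circ(\mu)=L(\mu)+\omega(\mu)\theta$ when $\mu$ is a multiloop. Since $\omega(C_\delta\mu)=\omega(\mu)+\delta$, formula \eqref{formula} becomes the fibrewise identity
\begin{equation}\label{fibre}
\langle\psi,L^\circ_s(\mu)\psi\rangle=\langle\psi,L^\circ_s(C_\delta\mu)\psi\rangle+\int_0^\delta\Big(f_{J(\mu,p)}(s)+\frac s2\Big)dp .
\end{equation}

We next bound the integrand. The operator $\log h(W_0)-\theta$ commutes with $s$, so its expectations on the fibres define a function $f(s)$ almost everywhere. By \eqref{scale} with $\eta=\theta$, this function has a Lipschitz version. By \eqref{sandwich} and the operator monotonicity of $\log$,
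\[
f_{J_0}(s)\leq f_{J(\mu,p)}(s)\leq f(s)
\]
for almost every $s$. All three functions are continuous, so the inequalities hold for every $s$.

Finally consider a periodic point with loop $\alpha$. The operators $\Lambda h(J)$, $J\subset(\alpha_1,\alpha_2)$, are form sums of monomials in the shear coordinates. The proofs of Propositions \ref{corners} and \ref{spiral}, restricted to triangulations containing $\alpha$, therefore apply to them on each $\cH_s$. In case (b) of Lemma \ref{stable}, the expectation of $\log(\Lambda h(J(\mu_k,p)))$ is thus squeezed between those of $\log A_j$ and $P_\alpha$. It converges to the latter by monotone convergence.

The integrands in \eqref{fibre} are now known to be uniformly bounded and to converge almost everywhere. The rest of the proof of Theorem \ref{extension} applies without change. It gives a continuous extension to $\cM$ that is linear in the transverse measure, and whose value on a closed curve is the expectation of $P_\alpha$ on $\cH_s$.
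\end{proof}

Polarization gives (vi), and the Main Theorem is proved.

\section{Future perspectives}\label{sec:future}

The operators $L(\lambda)$ lead to several questions that we have not answered.

(1) \emph{A single perimeter.} Our norm estimates involve the operator $\theta$, which shifts the perimeter, and this is why self-adjointness is obtained on $\cH$ only. We expect it to hold on every $\cH_s$. Closed surfaces would need a different starting point, since our transversals issue from a puncture.

(2) \emph{Commutators and spectrum.} Classically, the Poisson bracket of two length functions is bounded by the intersection number. One may ask whether $[L(\lambda),L(\mu)]$ is bounded by a multiple of $i(\lambda,\mu)$. One may also ask whether $L(\lambda)$ always has purely absolutely continuous spectrum, as it does for closed curves \cite{Ka2}. A positive answer would be a step towards quantizing the shear coordinates of an arbitrary maximal lamination.

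(3) \emph{Higher rank.} In higher Teichm\"uller theory there is a sum of corners for each simple root, and on a punctured disc these sums give the generators of the positive representations \cite{FI,SS}. It would be interesting to find the analogue of \eqref{formula} for higher laminations. The main missing ingredient is a substitute for first return induction.

\end{document}
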